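\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\sm}{\setminus}

\title{Minimum $d$-degree thresholds for Hamilton $\ell$-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that $k-\ell$ does not divide $k$. K\"uhn, Mycroft and Osthus found asymptotically the minimum codegree which forces a Hamilton $\ell$-cycle in a $k$-uniform hypergraph. We determine the corresponding minimum $d$-degree threshold for every $d\ge\ell$. It is the largest of $k-d$ explicit binomial tail probabilities, with one further candidate $2^{-(k-\ell)}$ when $d=\ell$. In particular, we obtain the minimum vertex degree threshold for loose Hamilton cycles in every uniformity. As $k\to\infty$, the same formula holds for all but a vanishing proportion of the pairs $(\ell,d)$ with $d<\ell$.
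\end{abstract}

\maketitle

\section{Introduction}

A \emph{$k$-graph} $H$ is a family of $k$-element subsets, called \emph{edges}, of a vertex set $V(H)$. The \emph{degree} of a set of vertices is the number of edges containing it. For $1\le d<k$ we write $\delta_d(H)$ for the least degree of a $d$-set.

For $1\le\ell<k$, an \emph{$\ell$-cycle} is formed by placing vertices around a circle and taking as edges intervals of $k$ vertices, each starting $k-\ell$ places after the previous one. An $\ell$-cycle in $H$ is \emph{Hamilton} if it uses every vertex. Let $h_d(k,\ell)$ be the infimum of those $h$ such that, for all large $n$ divisible by $k-\ell$, every $n$-vertex $k$-graph with $\delta_d(H)\ge h\binom{n-d}{k-d}$ has a Hamilton $\ell$-cycle. Throughout the paper
$$s:=k-\ell,\qquad m:=k-d,\qquad a:=\lceil k/s\rceil s .$$

R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS} proved that $h_{k-1}(k,k-1)=1/2$. It follows that $h_d(k,\ell)=1/2$ whenever $s\mid k$ and $d\ge\ell$ (see~\cite{LS} and~\cite[Section~4.1]{Sun}). For the other values of $\ell$, K\"uhn, Mycroft and Osthus proved the following theorem, which extends work of H\`an and Schacht~\cite{HS}.

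\begin{theo}[\cite{KMO}]\label{kmo}
If $k\ge3$ and $s\nmid k$, then $h_{k-1}(k,\ell)=1/a$.
\end{theo}

The exact form of this result is now known. It is due to Han and Zhao~\cite{HZ1} for $\ell<k/2$, and was completed by Lu and Yuan~\cite{LY}, building on work of Gan, Han and Xu. Much less is known for smaller $d$. The case $d=k-2$ was settled by Bu\ss, H\`an and Schacht~\cite{BHS} for $k=3$, by Bastos, Mota, Schacht, Schnitzer and Schulenburg~\cite{BMSSS} for $\ell<k/2$, and by Lang and Sanhueza-Matamala~\cite{LS} whenever $s\nmid k$. The last paper also reduces the case $d>\ell$ to a fractional tiling problem. Gan, Han, Sun and Wang~\cite{GHSW} and Han, Sun and Wang~\cite{HSW} solved some further cases with $\ell<k/2$, chiefly for $d=k-3$.

Our main result determines the threshold for all $d\ge\ell$. From now on we assume that $s\nmid k$, and write $k=qs+r$ with $0<r<s$. Define
\begin{equation}\label{defsigma}
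P_j:=\max\Big\{\frac ja,\frac{j-r}{k-r}\Big\},\qquad
\sigma_j:=\Pr\big(\Bin(m,P_j)\ge j\big),\qquad
\sigma:=\max_{1\le j\le m}\sigma_j .
\end{equation}

\begin{theo}\label{main}
Suppose that $1\le\ell\le d\le k-1$ and $s\nmid k$. Then
$$h_d(k,\ell)=\begin{cases}\sigma&\text{if }d>\ell,\\ \max\{\sigma,2^{-s}\}&\text{if }d=\ell.\end{cases}$$
\end{theo}

Theorem~\ref{kmo} is the case $m=1$. In a wide range the maximum in~\eqref{defsigma} is its first term. Put $R:=r(q+1)$.

\begin{prop}\label{simple}
The maximum in~\eqref{defsigma} is attained at $j=1$ or at some $j>R$. If $m\le R$ or $d\ge(k-1)/2$, then $\sigma=1-(1-1/a)^{k-d}$.
\end{prop}

The later terms cannot be omitted. For example, the vertex degree threshold for loose Hamilton cycles is
$$h_1(k,1)=\max\Big\{1-\Big(1-\frac1{2k-2}\Big)^{k-1},\ \max_{1\le i\le k-2}\Pr\Big(\Bin\Big(k-1,\frac i{k-1}\Big)>i\Big)\Big\}.$$
By the solution of a conjecture of Chv\'atal~\cite{Jan,BPR}, the inner maximum is attained at the integer nearest to $2(k-1)/3$. For $k=3$ we recover the value $7/16$ of~\cite{BHS}. As $k\to\infty$, the first expression tends to $1-e^{-1/2}$ and the second to $1/2$.

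Our second result concerns $d<\ell$. Put $\Delta:=(4m/s)\exp(-s^3/(16m^2))$.

\begin{theo}\label{small}
Suppose that $1\le d<\ell<k$ and $s\nmid k$. Then $\sigma\le h_d(k,\ell)\le\sigma+\Delta$. Moreover, $h_d(k,\ell)=\sigma$ if
\begin{equation}\label{cond}
d^2s^3\ge2000\,k^2m^2\log k .
\end{equation}
\end{theo}

For large $k$, condition~\eqref{cond} holds whenever $d,s\ge k^{5/6}$. So the two theorems give the threshold for all but $O(k^{11/6})$ of the $(k-1)^2$ pairs $(\ell,d)$. We do not determine it for the remaining pairs. The next section shows that it can exceed $\sigma$ when $s$ is small, and also when $d$ is small.

\section{Extremal examples and outline of the proofs}\label{sec:ex}

Let $p_i:=1/a$ for $1\le i\le R$ and $p_i:=1/(qs)$ for $R<i\le k$. Note that $2\le R<k$, that the $p_i$ are non-decreasing with sum $1$, and that $P_j=p_1+\dots+p_j$.

Number the vertices of a long $\ell$-cycle so that its edges start at the positions congruent to $1$ modulo $s$. The vertices at positions congruent to $1,\dots,r$ have degree $q+1$, and all others have degree $q$. Every edge has $R$ vertices of the first kind. If the cycle has $n$ vertices, then it has $n/s$ edges, and every vertex set $A$ satisfies $|A|=\sum_e\sum_{v\in e\cap A}1/\deg(v)$. Hence
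\begin{equation}\label{count}
\begin{aligned}
&|A|\ge P_jn&&\text{if $|e\cap A|\ge j$ for every edge $e$,}\\
&|A|\le jn/(qs)&&\text{if $|e\cap A|\le j$ for every edge $e$.}
\end{aligned}
\end{equation}

The next two propositions give all our lower bounds. The first refines the usual space barrier. The second is due to Han and Zhao~\cite{HZ2}, who also considered constructions of the first kind.

\begin{prop}\label{space}
For every $d$ we have $h_d(k,\ell)\ge\sigma$.
\end{prop}

\begin{proof}
Fix $j\le m$ and a set $A$ of $\lceil P_jn\rceil-1$ of the $n$ vertices. Take as edges all $k$-sets with at least $j$ vertices in $A$. The minimum $d$-degree is $(\sigma_j+o(1))\binom{n-d}m$, and by~\eqref{count} there is no Hamilton $\ell$-cycle.
\end{proof}

\begin{prop}\label{conn}
If $d\le\ell$, then $h_d(k,\ell)\ge2^{-s}$.
\end{prop}

\begin{proof}
Let $|A|=\lfloor n/2\rfloor$ and $i=\lfloor(\ell-1)/2\rfloor$. Take as edges all $k$-sets $e$ with $|e\cap A|\le i$ or $|e\cap A|\ge i+s+1$. An $\ell$-set with at most $i$ vertices in $A$ is completed to an edge by any $s$ further vertices outside $A$. Any other $\ell$-set is completed by any $s$ further vertices of $A$. By averaging, $\delta_d\ge(2^{-s}-o(1))\binom{n-d}m$.

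Along an $\ell$-cycle, $|e\cap A|$ changes by at most $s$ at each step, so all its edges are of the same kind. Thus either $A$ or its complement meets each of them in at most $\ell/2$ vertices. Since $\ell<qs$, by~\eqref{count} the cycle is not Hamilton when $n$ is large.
\end{proof}

These examples show that a hypothesis such as~\eqref{cond} is needed. First, $\sigma\le m/k$ by Markov's inequality, as $P_j\le j/k$. So if $m=2s$ and $k$ is large, then $h_d(k,\ell)>\sigma$ for $s\le\frac12\log_2k$, whereas~\eqref{cond} holds for $32000\log k\le s\le k/4$.

Secondly, let $d=1$ and $k=2s+1$ with $s$ large. Then $\sigma_1\to1-e^{-2/3}<1/2$, and $P_j=(j-1)/m$ for $j>R$. By Proposition~\ref{simple} and~\cite{Jan}, we have $\sigma=\sigma_j$ for some $j=4s/3+O(1)$. To the example of Proposition~\ref{space} add all $k$-sets with at most $j-s-1$ vertices in $A$. No $\ell$-cycle uses both old and new edges, so by~\eqref{count} there is still no Hamilton $\ell$-cycle. The relative minimum degree has increased by a constant, so $h_1(k,\ell)>\sigma$.

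We now outline the upper bounds. By linear programming duality, an obstruction to covering almost all vertices by $\ell$-paths is a weighting of the vertices. To rule it out we need a sharp tail bound for a weighted sum of order statistics. This is Lemma~\ref{tail}, our main new ingredient. The analogous link between matchings and sums of random variables is due to Alon, Frankl, Huang, R\"odl, Ruci\'nski and Sudakov~\cite{AFHRRS}. We start from the recent proof of Gaffke's conjecture by Vlassis and Thomas~\cite{VT}, which was used in~\cite{Fu,NW} to prove Feige's conjecture. When $m\le R$ all the weights are equal, and Lemma~\ref{tail} follows from~\cite{Fu}. In general we have to solve an optimisation problem whose answer depends on the weights.

In Section~\ref{sec:sub} we find a subgraph which is robustly connected and has no such obstruction. For $d<\ell$ this uses concentration of measure. The remaining sections follow the absorbing method of~\cite{RRS}, as in~\cite{HS,KMO}. Working with walks and their blow-ups is an idea we take from~\cite{LS}. Connecting and absorbing lemmas for $d\ge\ell$ also appear in~\cite{Sun}. We give full proofs, since we need these lemmas for $d<\ell$ too.

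\section{Definitions and preliminary results}

We write $x\ll y$ if $x$ is sufficiently small in terms of $y$; hierarchies are read from right to left. Random vertices are always independent and uniform in a set $V$ of size $n$. The \emph{density} of $Y\subseteq V^t$ is $|Y|/n^t$.

A \emph{walk} in a $k$-graph is a sequence $W=v_1\dots v_t$, with $t\ge\ell$ and $t\equiv\ell\pmod s$, such that $\{v_{is+1},\dots,v_{is+k}\}$ is an edge whenever $0\le i\le(t-k)/s$. Its \emph{ends} are the ordered sets of its first $\ell$ and its last $\ell$ entries. It is \emph{closed} if the ends are equal, and it is a \emph{path} if its entries are distinct. Let $\mm(W)$ be the vector which counts the occurrences of each vertex among $v_1,\dots,v_{t-\ell}$. Walks are concatenated by identifying a common end, and $\mm$ is additive under concatenation.

Two edges are \emph{adjacent} if they share at least $\ell$ vertices. A $k$-graph is \emph{connected} if it has no isolated vertex and any two edges are joined by a chain of adjacent edges.

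We use three kinds of walk inside a single edge. The first is obtained from \cite[Proposition~3.1]{KMO} by identifying the vertices in each vertex class.

\begin{prop}\label{walks}
Let $e=\{u_1,\dots,u_k\}$ be an edge and let $Q:=q(q+1)s$. Using only this edge we can form the following walks.
\begin{itemize}
\item[(1)] A walk with $k^2\ell s+k$ entries whose ends are any two given ordered $\ell$-subsets of $e$.
\item[(2)] A closed walk $W$ in which $\mm(W)$ takes the value $p_iQ$ at $u_i$, for each $i$.
\item[(3)] For any $B\subseteq e$ of size $k-\lceil s/2\rceil$, a walk with both ends inside $B$ which uses each vertex of $e\sm B$ exactly once.
\end{itemize}
\end{prop}

\begin{proof}
For (2), split $u_1,\dots,u_R$ into $r$ lists of length $q+1$, and split the other vertices into $s-r$ lists of length $q$. Fill the positions congruent to $i$ modulo $s$ by running cyclically through the $i$th list. Each interval $\{js+1,\dots,js+k\}$ receives every vertex once, and the sequence has period $Q$. Take its first $Q+\ell$ entries.

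For (3), consider a path with $q$ edges. Its $s-r$ positions $\ell+1,\dots,qs$ lie in every edge and in neither end. In a path with $q+1$ edges, the same holds for the $r$ positions $qs+1,\dots,k$. Choose one of these paths with at least $\lceil s/2\rceil$ such positions, and map its positions to $e$ according to their residues modulo $k$. A position lying in every edge shares its residue with no other position. So it suffices to send $\lceil s/2\rceil$ of these positions to $e\sm B$.
\end{proof}

\begin{lemma}\label{lattice}
Let $F$ be a connected $k$-graph, and let $A$ and $B$ be ordered $\ell$-sets, each contained in an edge of $F$.
\begin{itemize}
\item[(1)] There is a walk in $F$ from $A$ to $B$.
\item[(2)] Every $z\in\mathbb Z^{V(F)}$ whose sum is divisible by $s$ equals $\mm(W_1)-\mm(W_2)$ for some walks $W_1,W_2$ in $F$ from $A$ to $A$.
\end{itemize}
\end{lemma}

\begin{proof}
For (1), apply Proposition~\ref{walks}(1) along a chain of adjacent edges.

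The differences in (2) form a group $\Gamma$. It contains $\mm(W)$ for every closed walk $W$ in $F$, because by (1) we can go from $A$ to the end of $W$ and back, with or without traversing $W$. Exchanging $u_1$ and $u_k$ in Proposition~\ref{walks}(2) shows that $\mathbf 1_u-\mathbf 1_v\in\Gamma$ whenever $u,v$ lie in a common edge. As $F$ is connected, $\Gamma$ contains all vectors with sum zero. Proposition~\ref{walks}(1) gives a vector in $\Gamma$ with sum $(k^2\ell+1)s$. The periodic closed walk $u_1\dots u_ku_1\dots$ with $ks+\ell$ entries gives one with sum $ks$. Since $k^2\ell+1$ and $k$ are coprime, (2) follows.
\end{proof}

To turn walks into paths we use the counting form of a theorem of Erd\H os~\cite{Erd}.

\begin{lemma}\label{blow}
Let $1/n\ll c\ll\gamma,1/N,1/b$, and let $Y\subseteq V^N$ have density at least $\gamma$. Then at least $cn^{bN}$ arrays $(u_{i,j})_{i\le N,\,j\le b}$ of distinct vertices satisfy $(u_{1,j_1},\dots,u_{N,j_N})\in Y$ for all $j_1,\dots,j_N\in[b]$.
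\end{lemma}

Indeed, by $N$ applications of Jensen's inequality, a random array has the last property with probability at least $\gamma^{b^N}$.

\section{The tail inequality}

For $x\in[0,\infty)^m$, let $x_{(1)}\ge\dots\ge x_{(m)}$ be its entries in decreasing order, and put
$$\wt(x):=p_1x_{(1)}+\dots+p_mx_{(m)} .$$
This is the least value of $\sum_ip_{\pi(i)}x_i$ over injections $\pi\colon[m]\to[k]$. The following lemma holds for every $d$.

\begin{lemma}[Tail inequality]\label{tail}
If $X_1,\dots,X_m$ are independent non-negative random variables, each of mean at most $1$, then $\Pr(\wt(X_1,\dots,X_m)\ge1)\le\sigma$.
\end{lemma}

Let $E_1,\dots,E_{m+1}$ be independent exponential random variables of mean $1$. For $y\in\mathbb R^{m+1}$ put $K(y):=\Pr(\sum_iy_iE_i\le0)$. The function $K$ is symmetric, non-increasing in each coordinate, invariant under positive scaling, and continuous away from $0$.

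\begin{theo}[Vlassis and Thomas {\cite[Theorem~1]{VT}}]\label{vt}
If $X_1,\dots,X_m$ are as in Lemma~\ref{tail} and $0\le\alpha\le1$, then
$$\Pr\big(K(X_1-1,\dots,X_m-1,-1)\le\alpha\big)\le\alpha .$$
\end{theo}

We shall maximise $K$ over the vectors arising from $\wt(x)=1$. A local analysis will leave only a one-parameter family, which is handled by the next proposition.

\subsection{A one-parameter problem}

\begin{prop}\label{segment}
Let $j\ge3$ and $N\ge1$. Let $(X,Y)$ have density proportional to $x^{j-1}(1-x-y)^{N-1}$ on the triangle $x,y>0$, $x+y<1$. Suppose that $x_0,y_0,z_0>0$ have sum $1$, that $x_0\le(j-1)y_0$ and that $z_0\ge Ny_0$. Then
$$\Phi(\theta):=\Pr(X+\theta Y\le x_0+\theta y_0)$$
satisfies $\Phi(\theta)\le\max\{\Phi(0),\Phi(1)\}$ for all $\theta\in[0,1]$.
\end{prop}

\begin{proof}
We allow $N$ to be real. By continuity we may assume that $N>1$ and $z_0>Ny_0$. Put $\alpha=y_0/x_0$ and $\beta=y_0/z_0$, so that $(j-1)\alpha\ge1>N\beta$. Write $A=\theta\alpha$ and $B=(1-\theta)\beta$. The line $x+\theta y=x_0+\theta y_0$ is parametrised by
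$$(x,y,1-x-y)=\big(x_0(1+A\xi),\ y_0(1-\xi),\ z_0(1+B\xi)\big).$$
Hence $\Phi'(\theta)$ is a positive constant times
$$I(\theta):=\int\xi\rho(\xi)\,d\xi,\qquad\text{where }\ \rho(\xi):=(1+A\xi)^{j-1}(1+B\xi)^{N-1}.$$
All integrals here are over $-1/\max\{A,B\}<\xi\le1$, and we set $\rho=0$ elsewhere. Direct integration gives $I(0)=(1+\beta)^N(N\beta-1)/(N(N+1)\beta^2)<0$. For $0<\theta<1$,
\begin{equation}\label{Iprime}
I'(\theta)=(j-1)\alpha\psi(A)-(N-1)\beta\psi(B),\qquad\text{where }\ \psi(C):=\int\frac{\xi^2\rho(\xi)}{1+C\xi}\,d\xi .
\end{equation}
We determine the sign of $I'$ at each zero $\theta\in(0,1)$ of $I$.

Suppose first that $A\ge B$. As $\rho$ increases on its support, $\rho(\xi)-\rho(-\xi)$ is non-negative for $0<\xi<1$ and non-positive for $\xi>1$. Therefore $\int\xi^3\rho=\int(\xi^3-\xi)\rho\le0$, which says that $\psi'(0)\ge0$. Since $\psi$ is convex on $[0,A]$, we have $\psi(A)\ge\psi(B)>0$. So $I'(\theta)>0$ by~\eqref{Iprime}.

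Now suppose that $A<B$, and put $U=(j-1)A\psi(A)$. Integration by parts gives $U+(N-1)B\psi(B)=\int\xi^2\rho'=\rho(1)$. Thus~\eqref{Iprime} becomes $\theta(1-\theta)I'(\theta)=U-\theta\rho(1)$. With $\kappa=(j-1)A+NB$ we have
$$\frac{d}{d\xi}\Big[(\kappa\xi-1)(1+B\xi)\rho\Big]=\lambda\xi\rho+(j-1)A(\kappa+A)(B-A)\frac{\xi^2\rho}{1+A\xi},$$
where $\lambda=\kappa(\kappa+B)-(j-1)A(B-A)$. Integrating, we obtain $(\kappa-1)(1+B)\rho(1)=(\kappa+A)(B-A)U$. So $I'(\theta)$ has the sign of $(\kappa-1)(1+B)-\theta(\kappa+A)(B-A)$. On dividing this by $\theta(1+B-\theta(B-A))>0$ we get
$$\Lambda(\theta):=\frac{\kappa-1}{\theta}-\Big(\frac1{B-A}+\frac{1-\theta}{1+A}\Big)^{-1}.$$
The function $\Lambda$ is strictly increasing on the interval where $A<B$. Indeed, its first term equals $(j-1)\alpha-N\beta-(1-N\beta)/\theta$. Also $(B-A)^2<\beta<1$, so the bracket has derivative
$$\frac{\alpha+\beta}{(B-A)^2}-\frac{1+\alpha}{(1+A)^2}>0 .$$

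If the proposition fails, then $\Phi$ has its maximum at some $\theta_0\in(0,1)$, and $\Phi(\theta_0)>\Phi(0)$. Then $I(\theta_0)=0$ and $I'(\theta_0)\le0$. So $A<B$ at $\theta_0$ and $\Lambda(\theta_0)\le0$, whence $\Lambda<0$ on $(0,\theta_0)$. But $I(0)<0$ and $I$ is positive somewhere in $(0,\theta_0)$. At its first zero we therefore have both $I'\ge0$ and $\Lambda<0$, a contradiction.
\end{proof}

\subsection{The local analysis}
Put $c_i=p_i$ for $i\le m$ and $c_{m+1}=1-P_m\ge p_k$. So $c_1\le\dots\le c_{m+1}$ and $\sum_ic_i=1$. Let
$$\mathcal C:=\Big\{y\in\mathbb R^{m+1}\sm\{0\}:\ y_1\ge\dots\ge y_{m+1},\ \sum_ic_iy_i=0\Big\}.$$

\begin{lemma}\label{max}
The maximum of $K$ on $\mathcal C$ is $\sigma$. Moreover, $\sigma_j<\sigma$ whenever $2\le j\le\min\{m,R\}$.
\end{lemma}

\begin{proof}
Suppose that $y\in\mathcal C$ takes just two values, the larger of them $j$ times. Then $K(y)$ is the probability that $(E_1+\dots+E_j)/(E_1+\dots+E_{m+1})\le P_j$. This ratio is distributed as the $j$th smallest of $m$ independent uniform points of $[0,1]$, so $K(y)=\sigma_j$. This settles the case $m=1$, so assume that $m\ge2$.

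By scale invariance and compactness, $K$ has a maximiser $y\in\mathcal C$. Let $v_1>\dots>v_t$ be the values taken by $y$, and let $S_1,\dots,S_t$ be the corresponding intervals of indices. Note that $v_1>0>v_t$. Let $Z=\sum_iy_iE_i$, with characteristic function $\chi(\omega)=\prod_i(1-\mathrm i\omega y_i)^{-1}$. Define
$$g(z):=\frac1{2\pi}\int_{\mathbb R}\frac{\chi(\omega)}{1-\mathrm i\omega z}\,d\omega .$$
This is the density at $0$ of $Z+zE$, where $E$ is a further independent exponential variable. In particular $g>0$. As $\chi(\omega)=O(\omega^{-2})$, we may differentiate the inversion formula $K=\frac12-\frac1\pi\int_0^\infty\omega^{-1}\operatorname{Im}\chi(\omega)\,d\omega$, and we obtain $\partial_iK(y)=-g(y_i)$.

We can move within $\mathcal C$ in any direction $u$ which is constant on each $S_b$ and satisfies $\sum_ic_iu_i=0$. Hence, for some $\lambda>0$,
\begin{equation}\label{lagr}
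g(v_b)=\frac{\lambda}{|S_b|}\sum_{i\in S_b}c_i\quad\text{for all }b,\qquad\text{and so}\quad g(v_1)\le\dots\le g(v_t).
\end{equation}
If $y$ had only two non-zero entries, then $t=3$, $v_2=0$, and the density of $Z$ would have a strict maximum at $0$. This would give $g(v_3)<g(v_2)$, contrary to~\eqref{lagr}. So $\chi(\omega)=O(|\omega|^{-3})$. Consequently $g$ is $C^1$, and $K$ is $C^2$ near $y$ with
$$\partial_i\partial_jK(y)=-(1+\mathbf 1_{i=j})\,g[y_i,y_j].$$
Here $g[v,v']$ denotes $(g(v)-g(v'))/(v-v')$, or $g'(v)$ if $v=v'$. Put $\phi=1/g$. For a direction $u$ write $z_i=g(y_i)u_i$. The first derivative of $K$ in this direction is $-\sum_iz_i$, and the second is
\begin{equation}\label{hess}
\sum_{i,j}\phi[y_i,y_j]z_iz_j+\sum_i\phi'(y_i)z_i^2 .
\end{equation}

\emph{Step 1: $\phi$ is convex, and $\phi'(v_b)>0$ for all $b<t$.}
Convexity is a case of Ball's theorem~\cite{Ball}, and can be seen directly as follows. For $z\ne0$, let $F$ be the density of $Z+z(E+E'+E'')$, with three further independent exponentials. Evaluating $F$ and its derivatives at $0$, Fourier inversion gives
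$$g(z)=F+2zF'+z^2F'',\qquad g'(z)=-F'-zF'',\qquad g''(z)=2F''.$$
So $g^3\phi''=2g'^2-gg''=2(F'^2-FF'')$. This is non-negative, because a convolution of log-concave densities is log-concave. As $\phi$ is $C^1$, it is convex on $\mathbb R$.

By~\eqref{lagr} we have $\phi(v_t)\le\phi(v_b)$. So $\phi'(v_b)\ge0$ for $b<t$, with equality only if $g$ is constant on $[v_t,v_b]$. This is impossible, since $g$ is positive and analytic on $(-\infty,0)$ and tends to $0$ at $-\infty$.

\emph{Step 2: if $b<t$ and $|S_b|\ge2$, then $S_b$ contains $R$ and $R+1$.}
Otherwise $c_i$ is constant on $S_b$. Let $u$ be $1$ at the first index of $S_b$, $-1$ at the last, and $0$ elsewhere. Then $y+\eps u\in\mathcal C$ for small $\eps>0$. The first derivative vanishes, and~\eqref{hess} equals $2\phi'(v_b)g(v_b)^2>0$. This contradicts the choice of $y$.

\emph{Step 3: if $b\le t-2$, then $|S_b|\ge2$.}
Otherwise choose $u$ so that $z_i$ is $1$ on $S_b$, is $-1/|S_{b+1}|$ on $S_{b+1}$, and is $0$ elsewhere. The first derivative vanishes, and $\sum_ic_iu_i=0$ by~\eqref{lagr}. Now~\eqref{hess} equals
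$$2\big(\phi'(v_b)-\phi[v_b,v_{b+1}]\big)+\big(1+1/|S_{b+1}|\big)\phi'(v_{b+1}).$$
This is positive by Step~1, again a contradiction.

If $t=2$, then $K(y)\le\sigma$. If $t\ge3$, then Steps 2 and 3 show that $t=3$, $S_1=[j]$ and $S_2=\{j+1\}$ for some $R<j<m$. In this case put $N=m-j$ and $\theta=(v_2-v_3)/(v_1-v_3)$. Let $X$ and $Y$ be the ratios of $E_1+\dots+E_j$ and of $E_{j+1}$ to $E_1+\dots+E_{m+1}$. They have the density in Proposition~\ref{segment}. Since $\sum_ic_iy_i=0$, we have $K(y)=\Phi(\theta)$ with
$$x_0=P_j=\frac{j-r}{qs},\qquad y_0=\frac1{qs},\qquad z_0=\frac{k-j-1}{qs}.$$
The hypotheses of that proposition hold because $r\ge1$ and $d\ge1$. So $K(y)\le\max\{\sigma_j,\sigma_{j+1}\}\le\sigma$.

Finally, Step~2 shows that the two-valued vectors with $2\le j\le R$ are not maximisers.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{tail}]
Suppose that $\wt(x)\ge1$, and let $x'=x/\wt(x)$. After sorting, the vector $(x_1'-1,\dots,x_m'-1,-1)$ lies in $\mathcal C$. By monotonicity and Lemma~\ref{max}, we have $K(x_1-1,\dots,x_m-1,-1)\le\sigma$. Now apply Theorem~\ref{vt} with $\alpha=\sigma$.
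\end{proof}

\begin{proof}[Proof of Proposition~\ref{simple}]
By Lemma~\ref{max} it remains to show that $\sigma_j\le\sigma_1$ when $j>R$ and $d\ge(k-1)/2$. Here $j\ge3$, $P_j\le(j-1)/(k-1)$, $m-1\le(k-1)/2$ and $a\le2(k-1)$. Markov's inequality for the third factorial moment gives
$$\sigma_j\le\frac{m(m-1)(m-2)}{(k-1)^3}\cdot\frac{(j-1)^2}{j(j-2)}\le\frac m{3(k-1)} .$$
On the other hand, $\sigma_1\ge\frac m{2(k-1)}\big(1-\frac{m-1}{4(k-1)}\big)\ge\frac{7m}{16(k-1)}$.
\end{proof}

\section{Subgraph Lemma}\label{sec:sub}

Let $\tau$ be the upper bound claimed in Theorem~\ref{main} or~\ref{small}. Thus $\tau=\max\{\sigma,2^{-s}\}$ if $d=\ell$, and $\tau=\sigma+\Delta$ if $d<\ell$ and~\eqref{cond} fails. In all other cases $\tau=\sigma$. For the rest of the paper, $1/n\ll\eps\ll\eta,1/k$, and $H$ is a $k$-graph on $V$ with $|V|=n$ and $\delta_d(H)\ge(\tau+\eta)\binom{n-d}m$.

Two edges $e,e'$ are \emph{linked} if, with probability at least $\eps$, a set of $\lceil1/\eps\rceil$ random vertices together with $e\cup e'$ spans a chain of adjacent edges of $H$ from $e$ to $e'$. A \emph{weighting} is a function $w\colon V\to[0,\infty)$ with average at most $1$.

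For $G\subseteq H$ and $\beta>0$, let $G_\beta$ be the largest subgraph of $G$ in which every $\ell$-set has degree $0$ or at least $\beta n^s$. It is obtained by repeatedly deleting all edges through an $\ell$-set of smaller positive degree. So $|G\sm G_\beta|\le\beta n^k$, and $G_\beta$ grows as $\beta$ decreases.

\begin{lemma}[Subgraph lemma]\label{sub}
There is $G\subseteq H$ with the following properties.
\begin{itemize}
\item[(G1)] Any two edges of $G$ are linked.
\item[(G2)] For every weighting $w$, every $d$-set $D$ lies in at least $\eps n^m$ edges $e\in G$ with $\wt(w|_{e\sm D})<1$.
\item[(G3)] Every vertex $v$ lies in at least $\eps n^{k-1}$ edges $e\in H$ such that $e\sm\{v\}$ shares at least $k-\lceil s/2\rceil$ vertices with some edge of $G_\eps$.
\end{itemize}
\end{lemma}

For a $d$-set $D$, let $L_D$ be the set of $x\in V^m$ whose entries complete $D$ to an edge of $H$. Its density is at least $\tau+\eta/2$. For a weighting $w$, let $T_w$ be the set of $x\in V^m$ with $\wt(w(x_1),\dots,w(x_m))\ge1$. By Lemma~\ref{tail}, its density is at most $\sigma$.

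\begin{proof}[Proof of Lemma~\ref{sub} for $d\ge\ell$]
Take $G=H$. Then $G_\eps=H$, so (G3) holds. Also $L_D\sm T_w$ has density at least $\eta/2$, which gives (G2).

For (G1), pass from an $\ell$-subset of $e$ to one of $e'$ by at most $\ell$ exchanges of a single vertex, staying inside $e\cup e'$. Consider two consecutive $\ell$-sets $A,A'$. It suffices to show that, with probability bounded below in terms of $\eta$ and $k$, at most $2s$ random vertices supply equal or adjacent edges through $A$ and $A'$.

If $d>\ell$, then $s-1$ random vertices complete $A\cup A'$ to an edge with probability at least $\eta/2$. If $d=\ell$, let $U_A$ be the set of vertices $z$ such that $s-1$ random vertices complete $A\cup\{z\}$ to an edge with probability at least $\eta/(4s)$. Then $2^{-s}+\eta/2\le(|U_A|/n)^s+\eta/4$, so $|U_A|\ge(1/2+\eta/(4s))n$. The same holds for $A'$. Hence a random vertex $z$ lies in $U_A\cap U_{A'}$ with probability at least $\eta/(2s)$. Any edges through $A\cup\{z\}$ and $A'\cup\{z\}$ are adjacent.
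\end{proof}

Now let $d<\ell$, so that $m>s$. For $J\subseteq[m]$, a \emph{$J$-line} is a subset of $V^m$ obtained by fixing the coordinates outside $J$. To \emph{resample} $J$ is to replace the coordinates in $J$ by new random vertices. Put $\zeta:=e^{-s^2/(8m)}$ and $\mu:=\zeta/2^{m+2}$.

\begin{lemma}\label{conc}
Let $Y,Y'\subseteq V^m$ have density at least $2\zeta$. Then there is a set $J$ with $|J|<s/2$ such that, if $y$ is uniform and $y'$ is obtained from $y$ by resampling $J$, we have $\Pr(y\in Y,\ y'\in Y')\ge\mu^3$.
\end{lemma}

\begin{proof}
Call a line \emph{rich} if both sets have relative density at least $\mu$ in it. If the lemma fails, then for each $J$ with $|J|<s/2$ the proportion of rich $J$-lines is less than $\mu$. For all these $J$, delete from each set its points on rich $J$-lines, and its points on $J$-lines where it has relative density less than $\mu$. Each set loses density at most $2^{m+1}\mu<\zeta$. The remaining sets have density greater than $\zeta$, and are at Hamming distance at least $s/2$.

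Let $f$ be the Hamming distance to the first of them. The bounded differences inequality~\cite{McD} gives $\mathbb Ee^{\lambda(f-\mathbb Ef)}\le e^{\lambda^2m/8}$ for all real $\lambda$. For $\lambda>0$ it follows that
$$\zeta^2e^{\lambda s/2}<\mathbb Ee^{\lambda f}\cdot\mathbb Ee^{-\lambda f}\le e^{\lambda^2m/4}.$$
This is false for $\lambda=s/m$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{sub} for $d<\ell$]
Let $t=\lceil m/s\rceil$ and $\rho=(4\zeta)^{1/t}$. Since $2\le t\le2m/s$, we have $t\rho\le\Delta$. Fix $s$-sets $J_1,\dots,J_t$ with union $[m]$. For each $d$-set $D$, start with $L_D$ and repeatedly empty any $J_i$-line in which the current set has positive relative density less than $\rho$. Call the result $L'_D$. Let $\beta_i$ be the proportion of $J_i$-lines which miss $L_D'$. The density lost is at most $\rho\sum_i\beta_i\le t\rho$. Let $G$ consist of the edges formed by $D$ and a tuple in $L_D'$, over all $D$.

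\emph{Proof of (G2).} We show that $L_D'\sm T_w$ has density at least $\eta/2$. This is immediate if $\tau=\sigma+\Delta$, so assume~\eqref{cond}. Put $M=d^2/(8a)$ and $b=\lceil a/M\rceil$. As $a<2k$, we have $b+1\le34k^2/d^2$. As $k\ge4$, condition~\eqref{cond} gives $s^3/(16m^2)\ge(b+1)\log(16k)$. Therefore
$$b\le s\qquad\text{and}\qquad t\rho\le\Delta\le(8a)^{-b}.$$
Note that $\sigma\ge\sigma_1\ge m/(2a)$. So we are done if $T_w$ has density at most $m/(4a)$. Suppose that its density is larger.

Call a vertex \emph{heavy} if its weight exceeds $M$, and let $\gamma$ be the proportion of heavy vertices. Averaging over the injections in the definition of $\wt$ shows that every $x\in T_w$ has $\sum_iw(x_i)\ge k=m+d$. If heavy vertices are given weight zero, then the weight of a random vertex has mean at most $1$ and variance at most $M$. So by Chebyshev's inequality,
$$\frac m{4a}\le m\gamma+\frac{mM}{d^2}=m\gamma+\frac m{8a},$$
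and $\gamma\ge1/(8a)$. Every tuple with $b$ heavy coordinates lies in $T_w$. Since $b\le s$, it follows that $T_w$ has relative density at least $(8a)^{-b}\ge t\rho$ in every $J_i$-line. Hence $L_D'\cap T_w$ has density at most $\sigma-t\rho\max_i\beta_i$. As $L_D'$ has density at least $\sigma+\eta/2-\rho\sum_i\beta_i$, the claim follows.

\emph{Proof of (G1).} Take $x\in L'_D$ and resample $J_1,\dots,J_t$ in turn. With probability at least $\rho^t=4\zeta$, all the tuples obtained lie in $L_D'$, and then they give a chain of adjacent edges. Without conditioning, the last tuple is uniform in $V^m$. So $L_D'$, which is non-empty by the proof of (G2), has density at least $4\zeta$. Let $Y(D,x)$ be the set of those $y$ for which the probability of success, given that the last tuple is $y$, is at least $2\zeta$. This set has density at least $2\zeta$.

Suppose that $x'\in L_{D'}'$, where $|D\cap D'|\ge d-1$. Apply Lemma~\ref{conc} to $Y(D,x)$ and $Y(D',x')$. Run the two resampling processes, using the same random vertices for the coordinates outside $J$ of their last tuples. With probability at least $4\zeta^2\mu^3$ both succeed. Their last edges then share at least $k-1-|J|\ge\ell$ vertices. So at most $2ts$ random vertices join the edges given by $(D,x)$ and $(D',x')$.

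For arbitrary $D$ and $D'$, pass from one to the other by at most $d$ exchanges inside $D\cup D'$. For each intermediate set $D''$, a random tuple lies in $L'_{D''}$ with probability at least $4\zeta$. Join consecutive edges as above.

\emph{Proof of (G3).} Recall that $|G\sm G_\eps|\le\eps n^k$. So for at least half of the $(d-1)$-sets $D_0\not\ni v$ there is a $d$-set $D'\supseteq D_0$ such that the tuples completing $D'$ to an edge of $G_\eps$ form a set $Y'$ of density at least $2\zeta$. Apply Lemma~\ref{conc} to $L_{D_0\cup\{v\}}$ and $Y'$. At least $\mu^3n^m$ tuples of the first set agree with a tuple of $Y'$ outside fewer than $s/2$ coordinates. The corresponding edges of $H$ and $G_\eps$ share at least $k-\lceil s/2\rceil$ vertices other than $v$. Summing over $D_0$ gives (G3).
\end{proof}

Fix such a $G$ from now on. An ordered $\ell$-set is \emph{$\beta$-good} if it lies in an edge of $G_\beta$.

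\section{Connecting Lemma}

A \emph{connector} for disjoint ordered $\ell$-sets $A,B$ is a sequence $x$ such that $AxB$ is a path in $H$.

\begin{lemma}[Connecting lemma]\label{connect}
Let $1/n\ll c\ll\beta\le\eps$. For any disjoint $\beta$-good $A$ and $B$ there is $1\le b\le1/c$ such that $A,B$ have at least $cn^b$ connectors of length $b$.
\end{lemma}

\begin{proof}
Append $ks$ random vertices to $A$. With probability at least $\beta^k$ this gives a walk in $G_\beta$. Its last edge $e$ consists of random vertices. In the same way extend $B$ backwards to a walk with first edge $e'$. By (G1), with probability at least $\eps$ a further $\lceil1/\eps\rceil$ random vertices join $e$ to $e'$ by a chain. Let $x\in V^N$ be the sequence of all these random vertices. By Lemma~\ref{lattice}(1), with probability at least $\eps\beta^{2k}/2$ the entries of $x$ are distinct, avoid $Z:=A\cup B$, and contain all the inner entries of some walk from $A$ to $B$.

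We now replace repeated vertices by new ones. The \emph{type} of $x$ records which subsets of $Z\cup x$ are edges of $H$ and which are $\eps$-good, with vertices named by their positions in $Z$ or $x$. The number of types is bounded in terms of $N$ and $k$. Fix one walk for each type that admits one, so that these walks have bounded length. Some such type occurs with probability bounded below. Apply Lemma~\ref{blow} to the sequences of this type. In each resulting array, replace the successive occurrences of $x_i$ in the walk by $u_{i,1},u_{i,2},\dots$. An edge of the walk contains $x_i$ at most once, so it remains an edge. Thus a positive proportion of all arrays contain a connector in a fixed set of positions, and the lemma follows.
\end{proof}

\section{Absorbing Lemma}

An \emph{absorber} for an $s$-set $X$ is a path $P$ in $H-X$, with disjoint $\eps$-good ends, such that some path in $H$ with the same ends has vertex set $V(P)\cup X$.

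\begin{lemma}[Absorbing lemma]\label{absorb}
Let $1/n\ll c\ll\eps$. For every $s$-set $X$ there is $b\le1/c$ such that $X$ has at least $cn^b$ absorbers with $b$ vertices.
\end{lemma}

\begin{proof}
For each $v\in X$ choose a set $f_v$ of $k-1$ random vertices. By (G3) and Proposition~\ref{walks}(3), with probability at least $\eps$ the set $f_v\cup\{v\}$ is an edge which carries a walk $W_v$ using $v$ exactly once, with $\eps$-good ends inside $f_v$.

Use further random vertices to extend each end of each $W_v$ to an edge of $G$. Do the same for each vertex of each $f_v$; this succeeds with probability bounded below, by (G2) with $w=0$. Then use (G1) to join every two of these edges of $G$. With probability bounded below in terms of $\eps$ and $k$, all these steps succeed and all the random vertices are distinct and outside $X$. They then span a connected subgraph $F$ of $H$ which contains every vertex of every $f_v$, and in which every end of every $W_v$ lies in an edge.

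Let $A$ be an end of some $W_v$. By Lemma~\ref{lattice}(1), we can join the walks $W_v$ through $F$ into a walk $W_0$ from $A$ to $A$ which uses each vertex of $X$ exactly once. The vector $\mm(W_0)-\mathbf 1_X$ is supported on $V(F)$, and its sum is divisible by $s$. By Lemma~\ref{lattice}(2), it equals $\mm(W_1)-\mm(W_2)$ for walks $W_1,W_2$ in $F$ from $A$ to $A$. After appending the same closed walk to both, we may assume that $W_1$ has at least $2\ell$ entries. Now
$$\mm(W_0W_2)=\mm(W_1)+\mathbf 1_X .$$

Argue with types as in the proof of Lemma~\ref{connect}, with $Z=X$, fixing such a pair of walks for each suitable type. In each array, the walk $W_1$ becomes a path $P$ with disjoint $\eps$-good ends. By the displayed identity, we can assign the vertices of $P$ to the entries of $W_0W_2$ outside $X$, keeping both ends. So $P$ is an absorber for $X$, and the count follows as before.
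\end{proof}

We select connectors and absorbers by the usual random argument from~\cite{RRS}.

\begin{lemma}\label{select}
Let $1/n\ll\gamma\ll c,1/k$. Consider at most $n^{2k}$ families $\mathcal F_i\subseteq V^{b_i}$ of sequences of distinct vertices, where $1\le b_i\le1/c$ and $|\mathcal F_i|\ge cn^{b_i}$. Then $\bigcup_i\mathcal F_i$ contains a collection of disjoint sequences which covers at most $\gamma n$ vertices and includes at least $\gamma^2n$ members of each $\mathcal F_i$.
\end{lemma}

\begin{proof}
Choose each member of length $b$ independently with probability $\gamma^{3/2}n^{1-b}$. By Chernoff's bound, with probability $1-o(1)$ we choose at least $c\gamma^{3/2}n/2$ members of every family. The expected total length is at most $\gamma^{3/2}n/c^2$, and the expected number of intersecting pairs is at most $\gamma^3n/c^4$. By Markov's inequality, with probability at least $1/3$ neither quantity exceeds three times this bound. Fix an outcome with all these properties, and delete both members of each intersecting pair.
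\end{proof}

\section{Path Cover Lemma}

\begin{lemma}[Path cover lemma]\label{cover}
Let $1/n\ll1/L,\beta\ll\gamma\ll\eps$, and let $U\subseteq V$ with $|V\sm U|\le\eps n/2$. Then $G_\beta[U]$ contains disjoint paths, each with at least $L$ vertices, which cover all but at most $3\gamma n$ vertices of $U$.
\end{lemma}

\begin{proof}
Apply the weak hypergraph regularity lemma~\cite{Chung} to $G_\beta[U]$. It gives disjoint clusters $U_1,\dots,U_t\subseteq U$ of a common size $n'$, covering all but $\beta n$ vertices of $U$, where $t\ge1/\beta$ is bounded in terms of $\beta$ and $k$. All but $\beta t^k$ of the $k$-sets of clusters are \emph{regular}: any subsets of size at least $\beta n'$, one from each cluster, span a density within $\beta$ of the density spanned by the clusters. Let $\mathcal R$ be the $k$-graph on $[t]$ formed by the regular $k$-sets of density at least $2\beta$. All but at most $6\beta n^k$ edges of $G[U]$ lie across an edge of $\mathcal R$.

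Give each ordered edge $f=(i_1,\dots,i_k)$ of $\mathcal R$ a value $\lambda_f\ge0$, which places load $p_j\lambda_f$ on $i_j$ for each $j$. We claim that this can be done with total load at most $1$ on each element of $[t]$ and with $\sum_f\lambda_f\ge(1-\gamma)t$.

Suppose not. By linear programming duality there is $w\colon[t]\to[0,\infty)$ with sum less than $(1-\gamma)t$ such that
\begin{equation}\label{dual}
p_1w(i_1)+\dots+p_kw(i_k)\ge1\quad\text{for every ordered edge of }\mathcal R .
\end{equation}
Let $w_0$ be the $\lceil\gamma t\rceil$th smallest value of $w$. At least $(1-\gamma)t$ values are at least $w_0$, so $w_0<1$. Replace $w$ by $\max\{w-w_0,0\}/(1-w_0)$. Then~\eqref{dual} still holds, the sum is at most $t$, and $w$ vanishes on at least $\gamma t$ clusters.

Give each vertex the weight of its cluster, and give all other vertices weight zero. This is a weighting. Let $S$ be the union of the clusters of weight zero, so that $|S|\ge\gamma n/2$. By (G2), each $d$-set $D\subseteq S$ lies in at least $\eps n^m/2$ edges $e$ of $G[U]$ with $\wt(w|_{e\sm D})<1$. In total this gives more than $6\beta n^k$ edges, so one of them lies across an edge of $\mathcal R$. Ordering its vertices by decreasing weight, with $D$ last, contradicts~\eqref{dual}. This proves the claim.

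We may assume that $Q\mid L$. By repeating the walk of Proposition~\ref{walks}(2), we obtain for each $f$ a walk with $L+\ell$ entries which uses $i_j$ at most $p_jL+\ell$ times. For each $f$, greedily choose $\lfloor(1-\gamma)\lambda_fn'/L\rfloor$ paths in $G_\beta[U]$ which visit the clusters according to this walk, keeping all paths disjoint. At every stage at most $(1-\gamma)(1+\ell a/L)n'\le(1-\gamma/2)n'$ vertices of each cluster have been used. So the unused parts of the clusters of $f$ span density at least $\beta$, and Lemma~\ref{blow} supplies the next path. Together the paths cover at least $(1-\gamma)^2tn'-t^kL\ge|U|-3\gamma n$ vertices.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{small}}

Propositions~\ref{space} and~\ref{conn} give the lower bounds. For the upper bounds, let $H$ be as in Section~\ref{sec:sub}, with $s\mid n$. We must find a Hamilton $\ell$-cycle in $H$. Choose constants
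$$1/n\ll1/L\ll\gamma_3\ll c_2\ll\beta\ll\gamma_2\ll\gamma_1\ll c_1\ll\eps .$$

Apply Lemma~\ref{connect} with $\beta$ and $c_2$, and then Lemma~\ref{select} with $\gamma_3$. We obtain a collection $\mathcal B$ of disjoint sequences, covering a set $Z$ of at most $\gamma_3n$ vertices, which contains at least $\gamma_3^2n$ connectors for every pair of disjoint $\beta$-good ordered $\ell$-sets.

Next apply Lemma~\ref{absorb} with $c_1$. For each $s$-set, at least $c_1n^b/2$ of the absorbers obtained avoid $Z$. So Lemma~\ref{select} gives a collection $\mathcal A$ of disjoint absorbers outside $Z$, covering at most $\gamma_1n$ vertices, which contains at least $\gamma_1^2n$ absorbers for every $s$-set.

Join the members of $\mathcal A$ one at a time into a single path $P$ avoiding $Z$, using Lemma~\ref{connect} with $\eps$ and $c_1$. At each step at most $3\gamma_1n/c_1$ vertices are forbidden. They meet at most $3\gamma_1n^b/c_1^2<c_1n^b$ connectors of length $b$, so a suitable connector exists. The ends of $P$ are $\eps$-good, and hence $\beta$-good.

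Apply Lemma~\ref{cover}, with $\gamma_2$ in place of $\gamma$, to $U=V\sm(V(P)\cup Z)$. This gives at most $n/L$ disjoint paths with $\beta$-good ends which cover all but $3\gamma_2n$ vertices of $U$. Since $n/L+1\le\gamma_3^2n$, we can join these paths and $P$ into an $\ell$-cycle $C$ using distinct members of $\mathcal B$.

At most $(3\gamma_2+\gamma_3)n\le\gamma_1^2n$ vertices lie outside $C$. Their number is divisible by $s$, because both $n$ and $|V(C)|$ are. Split them into $s$-sets, and assign to each $s$-set its own absorber from $\mathcal A$. Replace each of these absorbers by the path with the same ends which also covers its $s$-set. The result is a Hamilton $\ell$-cycle of $H$. \qed

\begin{thebibliography}{99}

\bibitem{AFHRRS} N.~Alon, P.~Frankl, H.~Huang, V.~R\"odl, A.~Ruci\'nski and B.~Sudakov, Large matchings in uniform hypergraphs and the conjectures of Erd\H os and Samuels, \emph{J. Combin. Theory Ser. A} 119 (2012), 1200--1215.

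\bibitem{Ball} K.~Ball, Logarithmically concave functions and sections of convex sets in $\mathbb R^n$, \emph{Studia Math.} 88 (1988), 69--84.

\bibitem{BPR} L.~Barabesi, L.~Pratelli and P.~Rigo, On the Chv\'atal--Janson conjecture, \emph{Statist. Probab. Lett.} 194 (2023).

\bibitem{BMSSS} J.~de~O.~Bastos, G.~O.~Mota, M.~Schacht, J.~Schnitzer and F.~Schulenburg, Loose Hamiltonian cycles forced by large $(k-2)$-degree -- approximate version, \emph{SIAM J. Discrete Math.} 31 (2017), 2328--2347.

\bibitem{BHS} E.~Bu\ss, H.~H\`an and M.~Schacht, Minimum vertex degree conditions for loose Hamilton cycles in 3-uniform hypergraphs, \emph{J. Combin. Theory Ser. B} 103 (2013), 658--678.

\bibitem{Chung} F.~R.~K.~Chung, Regularity lemmas for hypergraphs and quasi-randomness, \emph{Random Structures Algorithms} 2 (1991), 241--252.

\bibitem{Erd} P.~Erd\H os, On extremal problems of graphs and generalized graphs, \emph{Israel J. Math.} 2 (1964), 183--190.

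\bibitem{Fu} W.~Fu, Y.~Han, G.~Wang, J.~Yan, P.~Zhang and Z.~Zhou, Sharp small-deviation inequalities for sums of independent nonnegative random variables, arXiv:2607.23980.

\bibitem{GHSW} L.~Gan, J.~Han, L.~Sun and G.~Wang, Large $Y_{k,b}$-tilings and Hamilton $\ell$-cycles in $k$-uniform hypergraphs, arXiv:2109.00722.

\bibitem{HS} H.~H\`an and M.~Schacht, Dirac-type results for loose Hamilton cycles in uniform hypergraphs, \emph{J. Combin. Theory Ser. B} 100 (2010), 332--346.

\bibitem{HSW} J.~Han, L.~Sun and G.~Wang, Minimum degree conditions for Hamilton $\ell$-cycles in $k$-uniform hypergraphs, arXiv:2503.05275.

\bibitem{HZ1} J.~Han and Y.~Zhao, Minimum codegree threshold for Hamilton $\ell$-cycles in $k$-uniform hypergraphs, \emph{J. Combin. Theory Ser. A} 132 (2015), 194--223.

\bibitem{HZ2} J.~Han and Y.~Zhao, Forbidding Hamilton cycles in uniform hypergraphs, \emph{J. Combin. Theory Ser. A} 143 (2016), 107--115.

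\bibitem{Jan} S.~Janson, On the probability that a binomial variable is at most its expectation, \emph{Statist. Probab. Lett.} 171 (2021).

\bibitem{KMO} D.~K\"uhn, R.~Mycroft and D.~Osthus, Hamilton $\ell$-cycles in uniform hypergraphs, \emph{J. Combin. Theory Ser. A} 117 (2010), 910--927.

\bibitem{LS} R.~Lang and N.~Sanhueza-Matamala, Loose Hamiltonicity, arXiv:2512.08837.

\bibitem{LY} H.~Lu and F.~Yuan, On the codegree threshold for Hamilton $\ell$-cycles in $k$-uniform hypergraphs, arXiv:2607.09245.

\bibitem{McD} C.~McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics 1989}, Cambridge University Press, 148--188.

\bibitem{NW} Z.~Nie and J.~Wei, On Feige's conjecture, arXiv:2607.24528.

\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski and E.~Szemer\'edi, An approximate Dirac-type theorem for $k$-uniform hypergraphs, \emph{Combinatorica} 28 (2008), 229--260.

\bibitem{Sun} L.~Sun, Minimum $d$-degree thresholds for colour-biased Hamilton $\ell$-cycles in hypergraphs, arXiv:2612.12759.

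\bibitem{VT} N.~Vlassis and P.~S.~Thomas, An exact distribution-free test for means of nonnegative random variables, arXiv:2607.08415.

\end{thebibliography}

\end{document}
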